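\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observations}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Poisson Structures of Corank One on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A Poisson structure of corank one is a codimension-one foliation with symplectic leaves. We show that every almost contact structure on a closed manifold is homotopic to such a foliation. In dimension at least five, the leaves can be taken dense and the leafwise symplectic form exact.
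\end{abstract}

\section*{Introduction}

A bivector field of constant rank is the same thing as a distribution with a nondegenerate $2$-form. It is {\em Poisson} when the distribution is tangent to a foliation and the form is closed along the leaves. The existence problem for regular Poisson structures thus combines two classical ones. The problem for foliations is flexible, by Thurston. The problem for symplectic forms is flexible on open manifolds, by Gromov, but not on closed ones.

Bertelson \cite{B1} began the study of their interaction, with the foliation held fixed. She showed that a foliation with a leafwise nondegenerate $2$-form need not carry a leafwise symplectic form, even if no leaf is compact. Her positive result \cite{B2} requires a function without leafwise local maxima, so it does not apply to closed manifolds. If the foliation is allowed to move, the h-principle holds on open manifolds, by Fernandes and Frejlich \cite{FF}. For closed manifolds and corank one, the literature offers only families of examples beyond dimension three. The best known is Mitsumatsu's structure on $S^5$ \cite{Mi}.

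This paper solves the existence problem in corank one: {\em on a closed orientable manifold, every bivector field of constant corank one is homotopic, among such fields, to a Poisson structure.} In dimension at least five we obtain much more. {\em The leaves can be taken dense, and the leafwise symplectic form can be taken to be the restriction of an exact $2$-form.} Foliations calibrated by a closed $2$-form have been studied as the analogue of taut foliations of $3$-manifolds. It turns out that, from dimension five on, their existence imposes no condition beyond the formal one.

The proof starts from a foliated manifold with concave boundary, of dimension two more than the given manifold $M$, where known h-principles provide a leafwise Liouville form. A Donaldson hypersurface that avoids the boundary is then a closed Poisson manifold. It differs from $M$ only by surgeries in the middle dimension. The main point is that all these surgeries can be performed by Dehn twists along Lagrangian spheres in the leaves.

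\section{Preliminaries}

\subsection{Terminology}

Everything is $C^\infty$. Foliations have codimension one, are cooriented, and are transverse to the boundary. A foliation is {\em minimal} if all its leaves are dense. Throughout,
$$n\geq 2,\qquad m=n+1 .$$

An {\em almost contact structure} on $M$ is a cooriented hyperplane field with a nondegenerate $2$-form. Up to homotopy, it is a complex structure on $TM\oplus\R$.

A {\em leafwise Liouville form} on $(M,\F)$ is a tangential $1$-form $\lambda$ such that $d_\F\lambda$ is nondegenerate. The pair $(\F,\lambda)$ is called an {\em exact symplectic foliation}. A boundary component is {\em concave} (resp.\ {\em convex}) if the Liouville vector field, dual to $\lambda$, enters (resp.\ exits) transversally through it. In either case $\lambda$ restricts there to a leafwise contact form.

A symplectic foliation is {\em strong} if its leafwise form extends to a closed $2$-form. Exact symplectic foliations are strong, as one sees by extending $\lambda$.

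\subsection{Description of the problem}

A Poisson structure of corank one on an oriented manifold determines an almost contact structure. The problem is to decide which homotopy classes arise.

\begin{obs}{\rm \

(I) On closed $3$-manifolds they all do, since every cooriented plane field is homotopic to a foliation \cite{Wo}. Strong symplectic foliations are then the taut ones, and Novikov's theorem excludes them from $S^3$.

(II) In dimension five, Mitsumatsu \cite{Mi} made Lawson's foliation of $S^5$ symplectic. His construction was extended by Mori \cite{Mo}, and by Gironella and Toussaint \cite{GT} to many simply connected $5$-manifolds. These methods leave open the case of $S^7$.

(III) If the leafwise form is only required to be {\em conformally} symplectic, general existence theorems are due to Bertelson and Meigniez \cite{BM} and to Gironella and Toussaint \cite{GT}.

(IV) Strong symplectic foliations have Donaldson hypersurfaces \cite{IM}, which satisfy a Lefschetz theorem \cite{MPP}. How much of Novikov's theorem survives for them is investigated in \cite{MT,V,GNT}.
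}\end{obs}

\begin{thm}\label{main}
Let $M$ be a closed connected manifold of dimension $2n+1\geq5$, and let $\xi$ be an almost contact structure on $M$. Then $M$ carries a minimal exact symplectic foliation whose almost contact structure is homotopic to $\xi$.
\end{thm}

Together with (I), this gives the following.

\begin{cor}
On a closed orientable manifold, every bivector field of constant corank one is homotopic, among such fields, to a Poisson structure.
\end{cor}

Homotopy spheres are stably parallelizable, so those of odd dimension are almost contact.

\begin{cor}
Every homotopy sphere of odd dimension at least five carries a strong symplectic foliation without compact leaves.
\end{cor}

\subsection{Flexibility theorems}

We state the special cases that will be used.

\begin{thm}[Meigniez {\cite[Theorems A and A$'$]{Me}}]\label{Mei}
Let $W$ be compact and connected, with $\dim W\geq4$ and $\chi(W)=0$. A cooriented $\Gamma_1$-structure on $W$ that restricts to a foliation of the (possibly empty) boundary is homotopic, relative to $\partial W$, to a minimal foliation.
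\end{thm}

\begin{thm}[Eliashberg--Murphy {\cite[Theorem 1.1]{EM}}]\label{ElM}
For $m\geq3$, there is a Liouville form on $S^{2m-1}\times[0,1]$ for which one end is concave and overtwisted, and the other is the standard convex sphere.
\end{thm}

\begin{thm}[Bertelson--Meigniez {\cite[Theorem B]{BM}}]\label{BeM}
Let $W$ be a compact cobordism of odd dimension at least five, with two nonempty ends and a minimal foliation $\F$. Every leafwise nondegenerate $2$-form is homotopic to $d_\F\lambda$ for a leafwise Liouville form $\lambda$ such that one prescribed end is convex, the other is concave, and all leaves of the boundary are overtwisted.
\end{thm}

The hypothesis in \cite{BM} is that $\F$ be taut and that each leaf meet both ends. It follows from minimality.

\begin{thm}[Borman--Eliashberg--Murphy {\cite[Theorem 1.6]{BEM}}]\label{BoEM}
On a closed manifold with a minimal foliation, let $\zeta_0$ and $\zeta_1$ be leafwise contact structures with overtwisted leaves. Any path $\zeta_\tau$ of leafwise almost contact structures between them is homotopic, with fixed ends, to a path induced by a leafwise isotopy.
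\end{thm}

The statement in \cite{BEM} is a weak homotopy equivalence, relative to a fixed family of overtwisted balls meeting every leaf. It implies ours as follows. By minimality, a thin flow box around a single overtwisted ball is such a family. Choose disjoint ones for $\zeta_0$ and $\zeta_1$, and let $\tau(x)$ be a function equal to $0$ on the first and $1$ on the second. Make $\zeta_{\tau(x)}$ contact relative to both boxes, and join it to each $\zeta_i$ relative to one box. Then apply Gray's theorem leafwise.

\subsection{Dehn surgery}\label{Dehn}

Put $\mathcal J=SO(2m)/U(m)$. The pair $(SO/U,\mathcal J)$ is $(2m-1)$-connected. The kernel of $\pi_{2m-1}(\mathcal J)\to\pi_{2m-1}(SO/U)$ is cyclic, and it is finite if $m$ is odd \cite{Ma}. A generator is the class $\gamma_0$ of $z\mapsto r_zJ_0r_z$, where $r_z$ is the reflection in $z^\perp$ and $J_0$ is constant. This is the obstruction to destabilizing the trivial stable complex structure of $S^{2m}$. Set
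$$\gamma=(-1)^m\gamma_0 .$$

Let $Y^{2m}$ be a connected stably complex cobordism between almost contact manifolds. Its stable structure is induced by an almost complex structure that is compatible with both ends and has one singular point, of type $\nu\gamma$ for some integer $\nu$. We call $\nu$ a {\em defect} of $Y$. For a closed stably framed manifold, the Gauss map shows that the singularity is $\frac{\chi}{2}\gamma_0$. Hence {\em connected sum with the standard framed $S^m\times S^m$ raises the defect by one}.

Lagrangian spheres are always parametrized. For such a sphere $\delta$ in a symplectic manifold $L^{2n}$, the bundle $TL|_\delta\oplus\C=(TS^n\oplus\R)\otimes\C$ has a {\em canonical trivialization}. The following operation is the generalized Dehn surgery of \cite{MT}.

\begin{lem}\label{twist}
Let $\delta$ be a Lagrangian sphere in a leaf of a minimal exact symplectic foliation of a closed manifold $M'$ of dimension $2n+1$. There are two cobordisms $Y_\pm$, each obtained from $M'\times[0,1]$ by attaching an $m$-handle along $\delta$, with the following properties.
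\begin{enumerate}
\item[i)] The upper boundary of $Y_\pm$ carries a minimal exact symplectic foliation.
\item[ii)] The almost contact structures of the two ends extend to an almost complex structure on $Y_+$, and to one with a single singular point, of type $\gamma$, on $Y_-$. Both extend stably, and the stable trivialization of the handle restricts on $\delta$ to the canonical one.
\item[iii)] The two framings of $\delta$, with their stable homotopies to the canonical trivialization, differ by a generator of $\pi_m(O,O(m))$.
\end{enumerate}
\end{lem}

\Pf By the theorems of Reeb, Weinstein and Moser, $\delta$ has a foliated neighborhood $T\times(-\eps,\eps)$, where $T$ is a disc bundle in $T^*S^n$ and each plaque has the canonical symplectic form. Let $\tau$ be a Dehn twist with compact support in $T$, or the inverse of one. Remove $\operatorname{supp}\tau\times\{0\}$, and glue in a new copy of $T\times(-\eps,\eps)$, by the identity for $t<0$ and by $\tau$ for $t>0$.

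The foliation and its leafwise $2$-form descend, and the leaves remain dense. For $t>0$ the Liouville form reads $\tau^*\lambda=\lambda+dG_t$ in the new chart. Here $G_t$ has compact support, because $H^1_c(T)=0$. Multiplying $G_t$ by a function of $t$ that vanishes near $0$ and equals $1$ near $\eps$ proves i).

To obtain $Y_\pm$, consider the trivial fibration with fiber $T$ over the rectangle $(-\eps,\eps)\times[0,1]$. Replace it by the Lefschetz fibration with one critical point and vanishing cycle $\delta$ (see \cite{Se}), using either orientation of the rectangle. Near the critical point, the projection is $q=\sum z_i^2$ or $\ol q$. Away from it, the fibers and the base define an almost complex structure $J$.

For $q$, the structure $J$ extends. For $\ol q$, we have $J=r_v\,i\,r_v$ with $v(z)=i\ol z$, and $v$ has degree $(-1)^m$. Extend $J$ stably by rotating $v$ into an additional coordinate axis. This proves ii). On the core $\R^m$ of the handle, the vector $v$ is normal, and its extension sweeps out a hemisphere of $S^m$. So the difference in iii) is $y\mapsto r_y$ on that hemisphere. This generates $\pi_m(O(m+1),O(m))$, and hence $\pi_m(O,O(m))$.
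\cqfd

\subsection{Clusters of Lagrangian spheres}

Let $L^{2n}$ be an exact symplectic manifold with a stable complex trivialization of $TL$. A Lagrangian sphere is {\em admissible} if its canonical trivialization is stably homotopic to the given one.

A Dehn twist along an admissible sphere $\delta$ preserves admissibility. Indeed, the trivialization extends over the Lefschetz fibration with fiber $L$ and vanishing cycle $\delta$. In that fibration, any Lagrangian sphere of $L$ is joined to its twisted image through Lagrangian spheres in the fibers.

Two spheres, or two homology classes, are {\em adjacent} if their intersection number is $\pm1$.

\begin{dfn}
A {\em cluster} is a finite family of oriented admissible spheres with connected adjacency graph, twelve of which have the intersection matrix of the Pham basis of the singularity
$$U_{12}:\quad z_1^3+z_2^3+z_3^4+z_4^2+\dots+z_m^2 .$$
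\end{dfn}

The Pham basis itself has connected adjacency graph. Let $V$ be the free abelian group on the spheres of a cluster, with its intersection form. Let $Q$ be the quadratic refinement that equals $1$ on each sphere $S$. For $n$ even, it is $Q(v)=\la v,v\ra/\la S,S\ra\in\Z$. For $n$ odd, it takes values in $\Z/2$. Let $\Delta\subset V$ be the orbit of the basis under the group generated by its Picard--Lefschetz transformations. Each element of $\Delta$ is represented by an admissible sphere arbitrarily close to the union of the cluster.

Adjacent classes lie in the same orbit, so $(V,\Delta)$ is a vanishing lattice. It contains the vanishing lattice of $U_{12}$, and therefore that of $E_6$. For such lattices, Ebeling \cite{Eb} in the symmetric case and Janssen \cite{J} in the skew case proved the following. Our use of $U_{12}$ and $E_6$ follows Beauville \cite{Bea}.

\begin{thm}[Ebeling, Janssen]\label{EJ}
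$\Delta=\{v\in V\,;\ Q(v)=1,\ \la v,V\ra=\Z\}$.
\end{thm}

\begin{lem}\label{lattice}
The adjacency graph of $\Delta$ is connected. There are $e,e'\in V$ with $\la e,e\ra=\la e',e'\ra=0$ and $\la e,e'\ra=1$. Every linear form $\ell:V\to\Z$ vanishes somewhere on $\Delta$, and takes the value $1$ on $\Delta$ if it is onto.
\end{lem}

\Pf Each generating transformation fixes a basis vector up to sign, so it preserves the component of the basis. This component is therefore all of $\Delta$.

For $n$ even, the lattice of $U_{12}$ contains two orthogonal hyperbolic planes. For $n$ odd, the lattice of $E_6$ is a sum of three. By the theory of elementary divisors, $\ell$ vanishes on a summand $H$ made of one plane in the first case, and of two in the second. On primitive vectors of $H$, the function $Q$ takes all possible values. Since $V=H\oplus H^\perp$, Theorem~\ref{EJ} shows that every coset of $H$ meets $\Delta$.
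\cqfd

\section{The construction}

Fix $(M,\xi)$ as in Theorem~\ref{main}. There are four steps. The first produces an exact symplectic foliation with concave boundary on a manifold $N$ of dimension $2m+1$. The second cuts out a closed submanifold $M'\subset N$ of codimension two. The third finds Lagrangian spheres in the leaves of $M'$. The fourth uses them to turn $M'$ into $M$.

\subsection{First step: a concave foliated manifold}

Theorem~\ref{BeM} requires a convex end. We will close that end with an attractor of the Liouville flow. The model is a foliated relative of the algebraic and dynamical Liouville domains of \cite{MNW,Hu}.

\begin{lem}\label{attractor}
There is a compact manifold $U\cong U_0\times[-1,1]$ of dimension $2m+1$, with a minimal exact symplectic foliation, such that
\begin{enumerate}
\item[i)] $\chi(U)=\chi(\partial U)=0$, and $\partial U$ is connected and concave, with dense overtwisted leaves;
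\item[ii)] the tangent bundle of the foliation is symplectically trivial;
\item[iii)] the foliation is null-homotopic as a $\Gamma_1$-structure.
\end{enumerate}
\end{lem}

\Pf Take a totally real number field of degree $m+1$. By Dirichlet's unit theorem, some unit acts on the ring of integers by a matrix $A\in SL(m+1,\Z)$ with eigenvalues
$$0<c<1<c_0<c_1<\dots<c_n .$$
Let $x=(t,z,q_1,\dots,q_n)$ be corresponding linear coordinates. The values of $t$ on the lattice are dense in $\R$. On $T^{m+1}\times\R^n\times\R$, consider the foliation $dt=0$ and the leafwise Liouville form
$$\lambda=e^\sigma dz+\sum p_i\,dq_i .$$
Both descend to the quotient by $(x,p_i,\sigma)\mapsto(Ax,\,p_i/c_i,\,\sigma-\log c_0)$. So do the functions $P_i=p_ie^{-a_i\sigma}$, where $a_i=\log c_i/\log c_0>1$.

The derivative of $P_i$ along the Liouville field $\partial_\sigma+\sum p_i\partial_{p_i}$ is $(1-a_i)P_i$. Hence $U=\{\sum P_i^2\leq1\}$ has concave boundary. It is the product of $D^n$ with a torus bundle over the circle, and the foliations of $U$ and $\partial U$ are minimal. The frame $\partial_\sigma$, $e^{-\sigma}\partial_z$, $e^{a_i\sigma}\partial_{p_i}$, $e^{-a_i\sigma}\partial_{q_i}$ proves ii).

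The foliation is transversely affine, with holonomy contained in the discrete group $G=\R\rtimes\la c,2\ra$. So its classifying map factors through $BG$. For $j\geq1$, the element $2$ acts by $2^j$ on the rational vector space $H_j(\R)=\Lambda^j_{\mathbb Q}\R$. It also acts trivially on $H_*(\la c,2\ra;H_j(\R))$, so these groups vanish. Thus $BG$ has the homology of a $2$-torus. The classifying space of cooriented $\Gamma_1$-structures is $2$-connected, by Mather and Thurston \cite{Th}. Every map from $BG$ to it is therefore null-homotopic, which proves iii).

It remains to make the boundary overtwisted. In the cobordism of Theorem~\ref{ElM}, the Liouville flow expands volume. So almost every trajectory that enters through the concave end reaches the convex end. Remove a thin flow tube around one that misses an overtwisted disc. What remains is a Liouville cobordism $E\cong D^{2m-1}\times[0,1]$, which is a piece of symplectization near its side. Its convex end embeds in any Darboux ball.

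A closed transversal in $\partial U$ has a neighborhood $S^1\times B$, with $B$ a Darboux ball. Scale $E$ down and attach $S^1\times E$ there, inserting a piece of symplectization to match the contact forms. Trim the side along a graph, so that the new boundary is transverse to the Liouville field. Smoothly we have only added a partial collar, so the other properties persist. Every boundary leaf now contains an overtwisted disc.
\cqfd

\begin{prop}\label{ambient}
There is a compact connected manifold $N$ containing $U$ in its interior, with a minimal exact symplectic foliation $(\F,\lambda)$ that extends the one on $U$ and has concave boundary. There are also maps $f:N\to M$ and $w:N\to\C$ with the following properties.
\begin{enumerate}
\item[i)] The map $f$ is $m$-connected. It is covered by a stable bundle map $b:TN\to TM$, under which the stable complex structures of $(\F,\lambda)$ and $\xi$ correspond up to homotopy.
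\item[ii)] The function $w$ vanishes transversally along a copy of $M$ in $\Int N$, and nowhere else. On this copy, framed by $dw$, the pair $(f,b)$ is the identity.
\item[iii)] There are disjoint $2$-discs in $N-\Int U$, with boundaries on $\partial U$, whose union $U^+$ with $U$ is simply connected. The map $f$ is constant on $U^+$.
\end{enumerate}
\end{prop}

\Pf Let $P=(M\times[-1,1])\sqcup U_0$. On the first component, let $(f,b)$ be the projection. On the second, let $f$ be constant, and define $b$ by the trivialization of Lemma~\ref{attractor}. Perform framed surgeries on spheres of dimension less than $m$ in $\Int P$ \cite[Theorem 1.2]{W}. First kill $\pi_1(U_0)$, keeping $f$ constant there. Then make $f$ $m$-connected.

Let $N$ be the trace, that is, $P\times[-1,1]$ with the handles attached on top. It is obtained from its top by attaching cells of dimension greater than $m$, so $f:N\to M$ is $m$-connected. On $M\times[-1,1]^2$, choose $w$ vanishing along $M\times\{0\}$ and equal to $1$ near the top. Extend it by $1$. Arrange that $\chi(N)=0$ by boundary connected sums with $S^m\times D^{m+1}$ or $S^{m+1}\times D^m$, on which $f$ and $w$ are constant. Push $U$ into the interior. Then ii) and iii) hold.

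Up to homotopy, $(N,U)$ has cells of dimension at most $2m-1$. The boundary $\partial N$ and the cobordism $W=N-\Int U$ are connected, with zero Euler characteristic. By Theorem~\ref{Mei}, $\partial N$ has a foliation that is null-homotopic as a $\Gamma_1$-structure. By Lemma~\ref{attractor} iii), the foliation of $\partial W$ then extends to a $\Gamma_1$-structure on $W$. By Theorem~\ref{Mei} again, it extends to a minimal foliation. This defines $\F$.

Through $b$, the bundle $T\F$ has a stable complex structure. Since $(SO/U,\mathcal J)$ is $(2m-1)$-connected, this structure comes from a leafwise nondegenerate $2$-form that equals $d_\F\lambda$ on $U$. Apply Theorem~\ref{BeM} to this form on $W$, with $\partial U$ as convex end.

The resulting homotopy joins the two leafwise contact structures that $U$ and $W$ induce on $\partial U$. By Theorem~\ref{BoEM}, after a leafwise isotopy of $W$ we may assume that the two structures agree and that the homotopy is constant along $\partial U$. Scale down the Liouville form of $W$ and glue it to that of $U$, inserting a piece of symplectization.
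\cqfd

\subsection{Second step: a closed hypersurface}

We adapt Donaldson's construction \cite{D,A} so that the zero set avoids the boundary. Closed foliated manifolds are treated in \cite{IM}, and convex boundaries in \cite{GP}. Near a concave boundary there is a holomorphic section that grows outward and does not vanish. To keep its logarithmic derivative bounded, we make the geometry complex hyperbolic there, instead of flat.

For $\beta>0$, put
$$\B_\beta=\{z\in\C^m;\ \beta|z|^2<1\},\qquad \varphi_\beta=-\beta^{-1}\log(1-\beta|z|^2).$$
Put also $\B_0=\C^m$ and $\varphi_0=|z|^2$. The form $\lambda_\beta=-d\varphi_\beta\circ i$ is a primitive of a complete K\"ahler form. For the connection $d-i\lambda_\beta$ on the trivial Hermitian line bundle, the holomorphic sections are the products $He^{-\varphi_\beta}$ with $H$ holomorphic. At distance $D$ from the origin, and for $\beta\leq1$, we have
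\begin{equation}\label{decay}
e^{-\varphi_\beta}=\cosh(\sqrt\beta D/2)^{-2/\beta}\leq4e^{-D}.
\end{equation}
The volume of balls grows at the exponential rate $m\sqrt\beta$.

\begin{lem}[Donaldson, Auroux {\cite[Proposition 3]{A}}]\label{Sard}
There is an integer $d\geq1$, depending only on $m$, with the following property. Let $\eta>0$ be small, and put $\eta'=\eta|\log\eta|^{-d}$. Let $H_t$, $t\in[-1,1]$, be a smooth family of complex functions on $\{|z|\leq2\}$, with $|H_t|\leq1$ and $\|\ol\partial H_t\|_{C^1}\leq\eta'$. Then there is a smooth path $y(t)\in\C$ with $|y(t)|\leq\eta$, such that
$$|H_t-y(t)|+|dH_t|\geq\eta'\quad\mbox{on } \{|z|\leq1\}.$$
\end{lem}

Fix $\beta_0>0$ so small that $\kappa=2m\sqrt{\beta_0}$ is less than $1/(8d)$, and put $a_0=1/\beta_0$.

\begin{dfn}
A {\em model} is a space $\B_\beta$, with $0\leq\beta\leq\beta_0$, together with a holomorphic section $s$ such that $\inf(|s|+|\nabla s|)>0$.
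\end{dfn}

Let $\alpha$ be the leafwise contact form on $\partial N$, and let $R_\alpha$ be its Reeb field. Form the compact manifold
$$\ol N=N\cup([-\infty,0]\times\partial N),$$
with $e^\sigma$ as smooth coordinate on the collar. On the collar put $\lambda=e^\sigma\alpha$, and take $\F$, $f$ and $w$ independent of $\sigma$.

Choose a smooth nondecreasing function $\psi$ that equals $0$ on $(-\infty,-\frac15]$ and $1$ on $[-\frac1{10},\infty)$. For large $k$, define a compatible leafwise complex structure $J_k$ on the open collar. On $\ker\alpha$ it is independent of $k$ and $\sigma$, and
$$J_k\partial_\sigma=\frac{a(\sigma)}{ke^\sigma}R_\alpha,\qquad a(\sigma)=a_0\,k^{\psi(\sigma/\log k)} .$$
Near $\sigma=0$ this does not depend on $k$. Extend it over $N$ independently of $k$. Give the leaves the metric $g_k=k\,d_\F\lambda(\cdot,J_k\cdot)$ and the connection $\nabla=d_\F-ik\lambda$. Put
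$$\sigma_k=-\tfrac14\log k,\qquad K_k=N\cup\{\sigma\geq\sigma_k-1\}.$$

\begin{lem}\label{geometry}
Every sequence $p_k\in K_k$, with $k\to\infty$, has a subsequence along which the leaves, pointed at $p_k$, converge to some $\B_\beta$ with $\beta\leq\beta_0$. The convergence is that of $g_k$, $J_k$ and $\nabla$, smoothly on compact sets, in suitable charts and unitary gauges.
\end{lem}

\Pf Over $N$ this is the usual rescaling, with $\beta=0$. Let $p_k=(\sigma_*,y)$ lie in the collar. Choose leafwise Darboux coordinates at $y$, in which $\alpha=dz+\alpha_0$ with $\alpha_0$ the radial Liouville form of $\C^n$, and in which $J_k|_{\ker\alpha}$ is standard at the origin. Put $\rho=ke^{\sigma_*}\geq k^{2/3}$. Rescale $z$ by $\rho$, and $\C^n$ by $\sqrt\rho$. Then
$$k\lambda=e^{\sigma-\sigma_*}(dz+\alpha_0),\qquad J_k\partial_\sigma=a(\sigma)e^{\sigma_*-\sigma}\partial_z .$$
On a $g_k$-ball of fixed radius, the $\C^n$-coordinate is bounded, and $z=O(\sqrt a)=o(\rho)$. So $J_k|_{\ker\alpha}$ converges to the standard structure.

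If $a(\sigma_*)$ stays bounded, then $\psi$ tends to zero at $\sigma_*/\log k$, and hence so does $\psi'$. Along a subsequence, $a$ then converges to a constant. For constant $a$, the formulas describe $\B_{1/a}$ in horospherical coordinates, with K\"ahler potential $a\sigma$.

Suppose instead that $a_*=a(\sigma_*)\to\infty$. The derivatives of $\log a$ are bounded. So in the coordinates $\sqrt{a_*}(\sigma-\sigma_*)$ and $z/\sqrt{a_*}$, the limit is flat. In both cases, radial gauges make the connections converge.
\cqfd

\begin{prop}\label{sections}
For large $k$ there are smooth functions $s_k:\ol N\to\C$ that do not vanish outside $\Int K_k$ and have the same argument as $w$ on $\partial\ol N$. They can be chosen so that, in Lemma~\ref{geometry}, a further subsequence of the $s_k$ converges to a model.
\end{prop}

\Pf Define
$$s^0=\frac w{|w|}\,e^{-a_0(\sigma-\sigma_k)}\quad\mbox{for } -\tfrac13\log k\leq\sigma\leq-\tfrac15\log k-1 .$$
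Cut it off over the next unit interval, where it tends to zero with $k$. Continue it toward $\partial\ol N$ with the same argument and with modulus at least $2$. Then $|s^0|\geq2$ outside $\Int K_k$.

Where $a=a_0$, the section $e^{-a_0\sigma}$ is holomorphic. The factor $w/|w|$ is asymptotically constant on $g_k$-balls. So within any fixed distance of $K_k$, the section $s^0$ and its leafwise derivatives are bounded independently of $k$, and $\ol\partial s^0$ tends to zero with all its derivatives.

Extend $g_k$ to an ambient metric by adding a very large multiple of the square of a fixed $1$-form defining $\F$. Leafwise balls of fixed radius are small in $\ol N$, so their holonomy is almost isometric. Choose $R_k\to\infty$ slowly. By Lemma~\ref{geometry}, each $p\in K_k$ is the center of a foliated chart $(z,t)$ of radius $R_k$, in which all the structures are within $o(1)$ of those of some $\B_\beta\times\R$.

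In this chart and its gauge, let $u_p$ be $e^{-\varphi_\beta}$, cut off at leafwise distance $R_k/4$ and in the range $2\leq|t|\leq3$. By (\ref{decay}) and Cauchy's estimates, at distance $D$ from $p$ we have
$$|\nabla^ju_p|\leq C_je^{-D/2},\qquad |\nabla^j\ol\partial u_p|\leq o(1)\,e^{-D/2}.$$

Take a maximal $\frac12$-separated set in $K_k$. The boxes $\{|z|\leq1,\ |t|\leq1\}$ around its points cover $K_k$. A ball of radius $D\leq R_k/2$ contains at most $Ce^{\kappa D}$ of these points. Here and below, $C$ denotes constants independent of $D$ and $k$. So a sum $\sum y_p(t)u_p$ with $|y_p|\leq\eta$ has leafwise $C^1$-norm at most $C\eta$. Its higher leafwise derivatives are bounded, and its $\ol\partial$ tends to zero.

Fix a large $D$. Color the points with at most $Ce^{\kappa D}$ colors, so that points of the same color are at least $D$ apart. Start with $s^0$ and a small constant $\eta_0$. Suppose that $|s^j|+|\nabla s^j|\geq\eta_j$ on the boxes of the first $j$ colors. For each point $p$ of the next color, apply Lemma~\ref{Sard} to $s^j/(Cu_p)$, with $\eta=\eta_j/C$. This is legitimate for large $k$. Subtract the resulting terms $y_p(t)u_p$ from $s^j$, and call the result $s^{j+1}$.

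On the earlier boxes, at most half of the bound $\eta_j$ is lost. On a new box, the other points of the same color contribute at most $C\eta_je^{-D/4}$. So there
$$|s^{j+1}|+|\nabla s^{j+1}|\ \geq\ C^{-1}\eta_j|\log\eta_j|^{-d}-C\eta_je^{-D/4}.$$
We may therefore take $\eta_{j+1}=(2C)^{-1}\eta_j|\log\eta_j|^{-d}$, provided that $2C^2|\log\eta_j|^d\leq e^{D/4}$. This recursion gives $|\log\eta_j|=O((j+1)^2)$, so $|\log\eta_j|^d=O(e^{2d\kappa D})$ for every color. Since $2d\kappa<\frac14$, the proviso holds when $D$ is large.

Let $s_k$ be the last section. If $\eta_0$ is small, then $|s_k-s^0|\leq1$, so $|s_k|\geq1$ outside $\Int K_k$. Also $s_k=s^0$ near $\partial\ol N$. The lower bound on $|s_k|+|\nabla s_k|$ does not depend on $k$. The convergence follows from Ascoli's theorem.
\cqfd

For large $k$, the set $M'=s_k^{-1}(0)$ is a closed $(2n+1)$-manifold, transverse to $\F$. Since $|\ol\partial s_k|<|\partial s_k|$ along it, its intersections with the leaves are symplectic. So $M'$ inherits an exact symplectic foliation $\F'$, with $T\F'\oplus\C\cong T\F|_{M'}$. Put $f'=f|_{M'}$. Then $b$ induces a stable bundle map $b'$ over $f'$, which we may take to be complex linear.

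Finally, join $s_k$ to $w$ by a generic homotopy that does not vanish on $\partial\ol N$. Its zero set is a {\em normal bordism} from $(f',b')$ to the identity of $M$, that is, a cobordism over which the map and the stable bundle map extend.

\subsection{Third step: Lagrangian spheres in the leaves}

\begin{lem}\label{model}
Let $(\B_\beta,s)$ be a model, and let $Z=s^{-1}(0)$. The pair $(\B_\beta,Z)$ is $n$-connected. Every finite subset of $H_n(Z)$ lies in the span of a cluster in $Z$.
\end{lem}

\Pf Write $s=He^{-\varphi_\beta}$. Let $\mathcal P$ be the space of polynomials of degree at most $13$, and put $Z_P=\{H+P=0\}$ for $P\in\mathcal P$. The sections $Pe^{-\varphi_\beta}$ and their derivatives tend to zero at infinity. So for $P$ in a bounded set, the derivative of $s+Pe^{-\varphi_\beta}$ is bounded below on $Z_P$, outside a fixed compact set. It follows that the singular points of the $Z_P$ stay in that compact set, and are therefore isolated. It also follows that symplectic parallel transport between the $Z_P$ has bounded speed at infinity. The metric being complete, Picard--Lefschetz theory applies as it does to a proper family.

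For a small generic $P$, the function $H+P$ is thus a Lefschetz fibration over $\C$, with finitely many critical points over each disc. Up to homotopy, $\B_\beta$ is then obtained from $Z$ by attaching $m$-cells along vanishing cycles. This proves the first assertion, and shows that vanishing cycles generate $H_n(Z)$.

The pairs $(P,x)$ with $x$ singular on $Z_P$ form an affine bundle over $\B_\beta$. Its projection to $\mathcal P$ is proper, with finite fibers. So the discriminant is an irreducible analytic hypersurface, and its generic member has a single node. Consider all vanishing cycles in $Z$ defined by paths to such members. They are Lagrangian spheres. They are admissible, since near the node they bound Lagrangian thimbles in $\B_\beta$. Their Dehn twists generate the monodromy group. By irreducibility, this group permutes their classes transitively up to sign.

Some $Z_P$ has a singular point of type $U_{12}$, since that germ is determined by its $13$-jet. So some twelve vanishing cycles form a Pham basis. Let $\mathcal K$ be their component in the adjacency graph of all vanishing classes. For any vanishing class $\delta$, Lemma~\ref{lattice} gives a class in $\mathcal K$ orthogonal to $\delta$. The twist along $\delta$ fixes that class, so it preserves $\mathcal K$. By transitivity, $\mathcal K$ is the whole graph. A large enough finite connected subgraph gives the required cluster.
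\cqfd

For $p\in K_k$, let $B(p,R)$ be the open $g_k$-ball in the leaf of $\F$ through $p$, and let $Z(p,R)=M'\cap B(p,R)$. For fixed $R$ and large $k$ the ball is contractible, so admissibility makes sense in $Z(p,R)$.

\begin{prop}\label{local}
For every $R$ there is $R'>R$ such that the following holds, for all large $k$ and all $p\in K_k$.
\begin{enumerate}
\item[i)] For $0\leq j\leq n$, every map $(D^j,S^{j-1})\to(B(p,R),Z(p,R))$ can be deformed into $Z(p,R')$, within $B(p,R')$ and relative to $S^{j-1}$.
\item[ii)] There is a cluster in $Z(p,R')$ whose span contains the image of $H_n(Z(p,R))$ in $H_n(Z(p,R'))$.
\end{enumerate}
\end{prop}

\Pf Otherwise there are counterexamples with $k$ and $R'$ tending to infinity. A subsequence converges to a model. There, the closed ball of radius $R+1$ and its intersection with $Z$ lie in a finite subcomplex of $(\B_\beta,Z)$. By Lemma~\ref{model}, both statements hold for this subcomplex inside some larger ball.

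Choose that ball with boundary transverse to $Z$. For large $k$, the pair that it forms with $Z$ is carried to the corresponding pair in the leaf by a diffeomorphism close to the chart. The symplectic forms are exact and converge, so Moser's argument transports the cluster. This is a contradiction.
\cqfd

For fixed $k$, a sufficiently thin transversal thickening of $(B(p,R),Z(p,R))$ is a product with an interval. We call it a {\em box}. By Moser's argument, a cluster in $Z(p,R)$ extends to a smooth family of clusters in the plaques of a thin box.

\begin{lem}\label{push}
There is $R_0$ such that the following holds for large $k$. Let $(A,A')$ be a finite complex of relative dimension at most $n$. Every map $(A,A')\to(K_k,M')$ can be deformed into $M'$, relative to $A'$, with each point staying in its leaf and within distance $R_0$ of its initial position.
\end{lem}

\Pf Subdivide $A$ very finely, and proceed by induction on skeleta. A simplex, together with the tracks of its faces, lies in a thin box whose radius is bounded independently of $k$. Apply Proposition~\ref{local} i) in that box, leaving the transversal coordinate unchanged. The radius is enlarged only $n+1$ times.
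\cqfd

The manifold $\ol N$ retracts leafwise onto $K_k$. So $(\ol N,M')$ is $n$-connected, and $f'$ is $n$-connected. Applied to leafwise paths, the lemma shows that each leaf of $\F$ meets $M'$ in a single leaf of $\F'$. Hence $\F'$ is minimal.

Let $R_1$ be the radius $R'$ given by Proposition~\ref{local} for $R=R_0+1$, and let $R_2$ be the one for $R=R_1+1$. A {\em small sphere at $p$} is a member of a cluster in $Z(p,R_1)$. It bounds a disc in $B(p,R_1)$, and so defines a relative homotopy class. Put $\pi=\pi_1(M')=\pi_1(\ol N)$.

\begin{prop}\label{spheres}
For large $k$, the following holds.
\begin{enumerate}
\item[i)] The $\Z[\pi]$-module $\pi_m(f')$ is generated by finitely many small spheres $S_1,\dots,S_{r_0}$, lying in distinct leaves.
\item[ii)] Given a leafwise path in $K_k$, any two small spheres at its ends are joined by a chain of successively adjacent admissible spheres. Each sphere of the chain lies in some $Z(p,R_2)$ with $p$ on the path.
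\end{enumerate}
\end{prop}

\Pf Triangulate $(K_k,M')$ finely, and deform the $n$-skeleton into $M'$ by Lemma~\ref{push}. Each $m$-simplex becomes a relative cycle in a box of radius $R_0+1$. The lifts of these cycles generate the relative $m$-th homology of the universal covers, which is $\pi_m(\ol N,M')$ by Hurewicz's theorem. By Proposition~\ref{local} ii), each cycle is a combination of small spheres. Since $f$ is $m$-connected, $\pi_m(\ol N,M')$ maps onto $\pi_m(f')$. Moving the spheres within their boxes puts them in distinct leaves. This proves i).

For ii), subdivide the path into steps of length less than $1$, and choose a small sphere at each vertex. Let $p$ be a vertex. Take a cluster in $Z(p,R_2)$ as in Proposition~\ref{local} ii), with lattice $V$ and orbit $\Delta$. Let $S$ be the sphere chosen at $p$, or at the next vertex. It is adjacent to a member of its own cluster, which lies in $Z(p,R_1+1)$. So $\la S,\cdot\ra:V\to\Z$ is onto. By Lemma~\ref{lattice}, $S$ is adjacent to an element of $\Delta$, and the adjacency graph of $\Delta$ is connected.
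\cqfd

We now use the recurrence inside $U$. Any point of $\ol N-U$ is joined to $U$ by an embedded leafwise arc that meets $U$ only at its end. After a small isotopy, the discs of Proposition~\ref{ambient} iii) miss this arc. The union of the arc with $U^+$ is then simply connected, and $f$ is null-homotopic on it.

Let $O'\Subset O$ be open regular neighborhoods of this union. Let $C\subset O'$ be the union of $U$, a thin collar of $\partial U$, and a thin closed flow box along the arc. By compactness, we obtain finitely many triples $C_l\subset O'_l\Subset O_l$, independent of $k$, such that
\begin{enumerate}
\item[(a)] the interiors of the $C_l$ contain $U$ and cover $\ol N$;
\item[(b)] each point of $C_l$ is joined to $U$ by a leafwise path in $C_l$;
\item[(c)] $O'_l$ and $O_l$ are simply connected, and $f|_{O_l}$ is null-homotopic.
\end{enumerate}
Fix these null-homotopies. They trivialize $T\F'$ stably over $M'\cap O_l$. A sphere that is admissible in a ball contained in $O_l$ is admissible for this trivialization.

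Measured in a fixed metric on $\ol N$, the diameter of $B(p,R)$ tends to zero as $k\to\infty$. So does the displacement of the retraction $\ol N\to K_k$. By Proposition~\ref{spheres} and Lemma~\ref{push}, we may fix $k$ from now on, so large that
\begin{enumerate}
\item[(d)] small spheres at two points joined by a leafwise path in $C_l$ are joined by a chain of adjacent admissible spheres in $O'_l$;
\item[(e)] every loop in $M'\cap O'_l$ bounds a disc in $M'\cap O_l$, and any two points of $M'\cap O'_l$ are joined in $M'\cap O_l$.
\end{enumerate}

\subsection{Fourth step and proof of the main theorem}

We first recall some surgery theory \cite[Chapters 1, 5 and 6]{W}. A {\em handle datum} is an embedding $S^n\times D^m\to M'$, together with an extension of $(f',b')$ over the corresponding $m$-handle. Once lifted to the universal cover, it has a class in $\pi_m(f')$. A {\em link} is a finite family of disjoint data. Its {\em trace} is the normal bordism that it defines.

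By Smale--Hirsch theory, a homotopy between two data, viewed as representatives of an element of $\pi_m(f')$, determines a framed immersion $h:S^n\times[0,1]\to M'\times[0,1]$ joining them. These immersions have intersection and self-intersection numbers
$$h\cdot h'\in\Z[\pi],\qquad \mu(h)\in\Z[\pi]/\la\theta-(-1)^m\theta^{-1};\ \theta\in\pi\ra ,$$
which add under concatenation. We need three standard facts.

\begin{enumerate}
\item[(W1)] If two links are joined by immersions whose numbers all vanish, their traces are isomorphic relative to $M'$. Indeed, since $2m\geq6$, the Whitney trick gives a framed concordance. Since $m\geq3$, this concordance is trivial \cite{Hud}.
\item[(W2)] Changing the bundle data at one end of $h$ by a generator of $\pi_m(O,O(m))$ changes $\mu(h)$ by $\pm1$.
\item[(W3)] Handle slides do not change the trace. Adding a {\em Hopf pair}, that is, two trivial data linked once inside a ball, changes the trace by connected sum with the standard framed $S^m\times S^m$.
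\end{enumerate}

Let $\delta$ be an admissible sphere in $M'\cap O_l$. By (c) and Lemma~\ref{twist} ii), the map $(f',b')$ extends over both cobordisms $Y_\pm$, with complex linear bundle map. This gives two handle data $\delta^+$ and $\delta^-$. By Lemma~\ref{twist} iii), they differ as in (W2).

Regard the generators $S_1,\dots,S_{r_0}$ as the data $S_i^+$. For $i>r_0$, let $S_i$ be small, trivial, unlinked data. A {\em marked link} is a link $X_1,\dots,X_r$, with $r\geq r_0$, together with immersions $h_i$ from $X_i$ to $S_i$. By (W1), {\em its trace depends only on the numbers $h_i\cdot h_j$ and $\mu(h_i)$}. If $j>r_0$, sliding $X_i$ over $X_j$ replaces $h_i$ by a band sum $h_i\pm\theta h_j$. The numbers then change by the usual rules for a quadratic form.

Place the base point in $M'\cap\Int U$. Each component will be given a label $l(i)$, and $S_i$ will be lifted to the universal cover by paths in $O_{l(i)}$. For $i\leq r_0$, choose $l(i)$ so that $S_i$ is a small sphere at a point of $\Int C_{l(i)}$. For $p\in N\cap\Int C_l\cap\Int C_{l'}$, let $\theta(p;l,l')\in\pi$ be the class of a loop that goes to $p$ in $O_l$ and returns in $O_{l'}$. Call such an element {\em short for $(l,l')$}.

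The next lemma is a geometric form of Higman's linearization trick.

\begin{lem}\label{normal}
There is a marked link, with labels, whose trace is a normal bordism from $f'$ to the identity of $M$, and which has the following properties. All $\mu(h_i)$ vanish. For $i\neq j$, the number $h_i\cdot h_j$ is a sum of terms $\pm\theta$, with $\theta$ short for $(l(i),l(j))$.
\end{lem}

\Pf Take the normal bordism $Y$ of the second step, and make $Y\to M$ $m$-connected by interior surgeries. Then $(Y,M')$ and $(Y,M)$ are $n$-connected. Handle trading leaves only handles of indices $m$ and $m+1$, relative to $M'$. By duality, the cohomology of $(Y,M')$ in degree $m+1$ vanishes with all coefficients. So the boundary map of the handle complex is split injective.

Add trivial $m$-handles by (W3). A split injection $F\to F'$ of free modules, composed with $F'\subset F'\oplus F$, is carried by elementary automorphisms to the inclusion of the second summand. So the $(m+1)$-handles can be cancelled. Now $Y$ is the trace of a link, and the classes of its components generate $\pi_m(f')$.

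Add $r_0$ Hopf pairs. Slide one component of the $i$-th pair over the old components until its class is that of $S_i$. Then slide the old components over these new ones until their classes vanish. The link can now be marked. Choose the remaining labels arbitrarily.

Consider a term $\eps\theta$, with $\eps=\pm1$, of $h_i\cdot h_j$. We allow $i=j$, meaning a term of $\mu(h_i)$. Subdividing a loop and using (a), write
$$\theta=\theta(p_1;l_0,l_1)\cdots\theta(p_s;l_{s-1},l_s),\qquad l_0=l(i),\quad l_s=l(j).$$
If $i=j$, insert trivial factors so that $s\geq2$. Whenever $s\geq2$, write $\theta=\theta_1\theta_2$, with $\theta_1$ the first factor. Add a Hopf pair $X_u,X_v$, both with label $l_1$, so that $h_u\cdot h_v=1$. Perform the slides
$$h_i\mapsto h_i+\theta_1h_u,\qquad h_j\mapsto h_j-\eps\theta_2^{-1}h_v .$$
The term $\eps\theta$ disappears. The only other changes are that $h_i\cdot h_v=\theta_1$ and $h_u\cdot h_j=-\eps\theta_2$. These involve distinct components, and $\theta_2$ is a shorter product. Induction completes the proof.
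\cqfd

\begin{prop}\label{realize}
Prescribe labels $l(1),\dots,l(r)$, and numbers $h_i\cdot h_j$ for $i<j$ that are sums of short terms as in Lemma~\ref{normal}. If $n$ is odd, prescribe also signs $\eps_1,\dots,\eps_r$. Then there are admissible spheres $\delta_i\subset M'\cap O_{l(i)}$, in distinct leaves, with the following properties.
\begin{enumerate}
\item[i)] For any choice of signs, the data $\delta_i^\pm$ form a marked link with the prescribed numbers $h_i\cdot h_j$.
\item[ii)] If $n$ is odd, $\mu(h_i)=0$ for the sign $\eps_i$. If $n$ is even, $\mu(h_i)$ is $0$ for one sign and $1$ for the other.
\end{enumerate}
\end{prop}

\Pf {\em Leaves.} Choose leaves $E_i$ of $\F|_U$ that lie in distinct leaves $L_i$ of $\F$. For $i\leq r_0$, let $E_i$ be one that is reached, by a leafwise path in $C_{l(i)}$, from the point at which $S_i$ is small. For $i>r_0$, place $S_i$ and a small disc that it bounds in $M'\cap E_i$.

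Call a point {\em $i$-accessible} if it is joined to $E_i$ by a leafwise path in $C_{l(i)}$. By (b) and the density of $E_i$ in $U$, such points are dense on every transversal in $\Int C_{l(i)}$.

\smallskip
{\em Classes.} We will use finitely many boxes of radius $R_1$, each carrying a family of clusters. We center them on distinct leaves, other than the $L_i$, and make them thin. They are then disjoint from each other, from the $S_i$, and from the small discs. In a box, let $e_t$ and $e'_t$ be the copies at level $t$ of the classes $e,e'$ of Lemma~\ref{lattice}. A level is $i$-accessible if the center of its plaque is.

Define formal sums $v_i$ of small spheres in $L_i$ as follows. Start with $v_i=S_i$ if $i\leq r_0$, and with $v_i=0$ otherwise.
\begin{enumerate}
\item[1)] For each term $\pm\theta(p;l(i),l(j))$ of $h_i\cdot h_j$, with $i<j$, take a box centered near $p$. Choose levels $t_1<t_2<t_3<t_4$, such that $t_1,t_3$ are $i$-accessible and $t_2,t_4$ are $j$-accessible. Add $\pm(e_{t_1}-e_{t_3})$ to $v_i$, and add $e'_{t_2}-e'_{t_4}$ to $v_j$.
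\item[2)] For each $i$, take a box in $\Int U$, with $i$-accessible levels $t_1<t_2<t_3$. Add $c(e_{t_1}-e_{t_2})+(e'_{t_2}-e'_{t_3})$ to $v_i$, for an integer $c$.
\item[3)] If $n$ is odd, allow further boxes as in 1), with $i=j$ and $p\in\Int U$.
\end{enumerate}
The boxes of types 1) and 3) contribute $0$ to $Q(v_i)$. The box of type 2) contributes $\pm c$, and gives $\la v_i,e_{t_3}\ra=\pm1$. Choose $c$ so that $Q(v_i)=1$.

By (d), the clusters used for $v_i$, together with $S_i$ if $i\leq r_0$, are contained in a single cluster in $L_i\cap M'\cap O'_{l(i)}$. Perturb its spheres to general position. Let $G_i$ be a regular neighborhood of their union in $L_i\cap M'$. Then $H_n(G_i)$ is the free lattice of the cluster. By Theorem~\ref{EJ}, the class $v_i$ is represented by an admissible sphere $\delta_i\subset G_i$.

\smallskip
{\em Homotopies.} For each pair of levels that occurs in a difference in $v_i$, the spheres of the box sweep out cylinders between those levels. Let $A_i$ be the combination of these cylinders whose boundary is the sum of the box terms of $v_i$.

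Attach the cylinders abstractly to $G_i$. The resulting complex has free fundamental group. Kill a free basis by $2$-cells, which by (e) can be mapped to $M'\cap O_{l(i)}$. This gives an $(n-1)$-connected complex $G_i^+$. The boundaries of the cylinders are linearly independent, so $H_m(G_i^+)=0$.

In $G_i^+$, the sphere $\delta_i$ is homologous to $S_i$ if $i\leq r_0$, and to zero otherwise. By Hurewicz's theorem, the same holds up to homotopy. We obtain a homotopy from $\delta_i$ to $S_i$ inside $M'\cap O_{l(i)}$. By (c), it is a homotopy of representatives in $\pi_m(f')$, so it defines $h_i$. Since $H_m(G_i^+)=0$, its track is homologous, relative to its ends, to the sum of $A_i$ and a chain in $L_i$. As $O_{l(i)}$ is simply connected, all this lifts to the universal cover.

\smallskip
{\em Intersections.} Let $i<j$. Run $h_i$ first and $h_j$ afterward. Then $h_i\cdot h_j$ counts the intersections of the track of $h_i$ with $\delta_j$, and those of $S_i$ with the track of $h_j$. The second count is zero, because $S_i$ misses $L_j$ and the boxes. The first count is $A_i\cdot v_j$, because $\delta_j$ is homologous to $v_j$ in $G_j$, which misses $L_i$.

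Only the boxes of type 1) for the pair $(i,j)$ contribute. In such a box, the chain $e\times[t_1,t_3]$ meets $e'_{t_2}$ algebraically once and misses $e'_{t_4}$. The group element is $\theta(p;l(i),l(j))$. The right choice of signs in 1) therefore gives i).

\smallskip
{\em Self-intersections.} The homotopy $h_i$ stays in the simply connected set $O_{l(i)}$, so $\mu(h_i)$ is a multiple of the identity element of $\pi$. If $n$ is even, this multiple lies in $\Z/2$, and (W2) gives ii).

Let $n$ be odd. Then $2\mu(h_i)$ is the intersection number of $h_i$ with its framed push-off. Push off transversally to $\F'$ instead. This changes the number by a constant that depends only on $\eps_i$ and $S_i$. As above, the new number is $A_i\cdot v_i^\uparrow$, where $v_i^\uparrow$ is the pushed-off cycle. It is a sum of contributions of the separate boxes.

A box of type 3) contributes the linking number of $\pm(e_{t_1}-e_{t_3})$ and $e'_{t_2}-e'_{t_4}$, once in each order. For $n$ odd this linking number is symmetric, so the contribution is $\pm2$, with either sign available. A suitable number of such boxes makes $\mu(h_i)=0$. These boxes change neither $Q(v_i)$ nor the numbers $h_i\cdot h_j$.
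\cqfd

{\em Proof of Theorem~\ref{main}.} Take the link of Lemma~\ref{normal}, and let $\nu$ be a defect of its trace. Add $s$ further Hopf pairs, and call the new trace $Y$. The link still has the properties of Lemma~\ref{normal}. By Section~\ref{Dehn}, $Y$ has defect $\nu+s$.

If $n$ is odd, take $s\geq|\nu|$, so that $0\leq\nu+s\leq2s$. Apply Proposition~\ref{realize} with exactly $\nu+s$ negative signs.

If $n$ is even, then $\gamma$ has finite order, and we let $s$ be that order. Apply Proposition~\ref{realize}. Single out one component $X_u$ in each of the last $s$ pairs $X_u,X_v$. On all other components, choose the sign for which $\mu=0$. Choose the $s$ remaining signs so that the total number of negative signs is congruent to $\nu$ modulo $s$. Whenever this gives $\mu(h_u)=1$, slide $X_u$ over $X_v$ in the link of $Y$. That slide changes $\mu(h_u)$ to $1$ and affects no other number.

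In both cases, the Lagrangian link has the same numbers as the link of $Y$. By (W1), its trace is isomorphic to $Y$ relative to $M'$, as a normal bordism and hence as a stably complex cobordism. In particular, its upper boundary is $M$. By Lemma~\ref{twist} i), $M$ carries a minimal exact symplectic foliation. Let $\xi'$ be its almost contact structure.

We now have two almost complex structures with isolated singularities on $Y$. They agree on $M'$ and lie in the same stable class relative to $M'$. One induces $\xi$ on $M$, and the other induces $\xi'$. By Lemma~\ref{twist} ii) and our choice of signs, the total singularity of each is $(\nu+s)\gamma$.

Move the singular points off the cores of the handles. The pair $(SO/U,\mathcal J)$ is $(2m-1)$-connected, and $m+1\leq2m-1$. So the two structures can be made to agree on a regular neighborhood of the union of $M'$ and the cores. The complement of this neighborhood is $M\times[0,1]$. Thus $\xi$ and $\xi'$ are both obtained from one almost contact structure by the action of the same element of $\pi_{2m-1}(\mathcal J)$ on the top cell. They are therefore homotopic.
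\cqfd

\begin{rmk}{\rm The attractor $U$ serves two purposes. It absorbs the Liouville flow, so that no nonzero cohomology class is needed. It also has dense leaves while its fundamental group dies in $N$. This is what allows a single leaf to contain parallel copies of a sphere that cancel over $\Z[\pi]$.

The foliation is an output of the construction and cannot be prescribed, as the examples of \cite{B1} show. We make no claim about higher corank.
}\end{rmk}

\end{document}
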